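\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{afir}[teo]{Claim}
\newtheorem{pr}[teo]{Proposition}
\newtheorem{bigteo}{Theorem}
\renewcommand{\thebigteo}{\Alph{bigteo}}
\newtheorem{bigcor}[bigteo]{Corollary}
\newtheorem{q}{Question}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\newtheorem{re}[teo]{Remark}

\newcommand{\F}{\mathcal F^{uu}}
\newcommand{\A}{\mathcal A}
\newcommand{\NC}{\mathcal N}
\newcommand{\loc}{\mathrm{loc}}

\title[Minimality of the strong unstable foliation]{Minimality of the strong unstable foliation for Anosov diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Anosov diffeomorphisms with an expanding one-dimensional center bundle. On a nilmanifold, we prove that either the strong unstable foliation is minimal, or the Franks--Manning conjugacy sends the closure of some leaf onto a proper subnilmanifold. In particular, the foliation is always minimal on a torus of any dimension when the linear part is totally irreducible. On an arbitrary closed manifold, we prove that minimality is $C^1$-open and $C^r$-dense among the transitive diffeomorphisms of this kind, for every $r\ge2$.
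\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every unstable leaf of a transitive Anosov diffeomorphism is dense. When the unstable bundle splits into a weak and a strong part, one may ask the same about the strong unstable leaves. For a linear map the answer is known, since the closure of a leaf is a subtorus or a subnilmanifold. For a nonlinear map it is much less clear, because the conjugacy to the linear model need not respect the strong leaves.

For robustly transitive non-hyperbolic systems with one-dimensional center, one of the two strong foliations is minimal in an open and dense set \cite{BDU,HHU}. Nobili \cite{No} extended this to attractors. These results do not apply to the strong unstable foliation of an Anosov map. That case was raised in \cite[Problem 1.10]{BDU}, and minimality was conjectured for families on $\mathbb T^3$ in \cite{GMK}.

Avila, Crovisier and Wilkinson \cite{ACW} proved that a property called $s$-transversality implies minimality. They ask for a nonlinear analogue of Ratner's orbit closure theorem \cite[Problem 1]{ACW}. They also set the goal, left to future work, of proving that minimality is $C^1$-open and $C^r$-dense on every manifold \cite[Theorem A]{ACW}. Two steps have been taken in these directions. Minimality on $\mathbb T^3$ is announced in \cite{ACW}, as joint work with Eskin, Potrie and Zhang that uses measure rigidity. Crovisier and Potrie \cite{CP} obtained minimality for the $C^2$ maps in a $C^1$-open and $C^1$-dense set, and asked for $C^r$ versions of their results.

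Here we describe the obstruction to minimality on all nilmanifolds, with no genericity assumption, and we prove $C^r$-density on all manifolds for $r\geq2$.

We start from the main device of \cite{No}. Saturating a strong unstable disk by stable disks gives a topological hypersurface $\Delta$, and each nearby central curve cuts $\Delta$ at one point. In \cite{No} this point is followed along a periodic central curve until it reaches a periodic orbit. We use it instead to compare different hypersurfaces $\Delta$. If those coming from one leaf always cross somewhere, the theorem of \cite{ACW} applies. Otherwise they are ordered along the central curves. We show that such an order forces a leaf to be algebraic on a nilmanifold, and that it has infinite codimension on any manifold.

\section{Statement of the results}

Let $M$ be a closed connected manifold and $r\in(1,\infty]$. We denote by $\A^r(M)$ the set of transitive $C^r$ Anosov diffeomorphisms whose unstable bundle has a dominated splitting
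$$E^u=E^c\oplus E^{uu},\qquad \dim E^c=1,\quad \dim E^{uu}\geq1,$$
where $E^{uu}$ is the more expanded bundle. It is tangent to the \emph{strong unstable foliation} $\F$. A \emph{leaf} means a leaf of $\F$, and a \emph{lamination} is a nonempty compact union of leaves. A lamination is \emph{minimal} if each of its leaves is dense in it. An invariant lamination is \emph{dynamically minimal} if it contains no smaller invariant lamination.

Suppose that $M=\Gamma\backslash N$ is a nilmanifold, with $N$ simply connected. By \cite{Fr,Ma}, there are a hyperbolic automorphism $A$ and a homeomorphism $h$ with $h\circ f=A\circ h$. Let $N^s$ and $N^u$ be the stable and unstable subgroups of $A$. We call a leaf $L$ \emph{flat} if $h(L)$ is an orbit of a subgroup
$$V=N^u\cap\ker\tau,$$
where $\tau:N\to\mathbb R$ is a nonzero continuous homomorphism vanishing on $N^s$. On a torus, this means that $h(L)$ is an affine hyperplane in an unstable leaf of $A$.

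\begin{bigteo}[nilmanifolds]\label{tA}
Let $M$ be a nilmanifold and $f\in\A^r(M)$, $r>1$.
\begin{enumerate}
\item Every invariant lamination $\Lambda\ne M$ contains a flat leaf. If $\Lambda$ is dynamically minimal, all its leaves are flat.
\item The closure of a flat leaf is a minimal lamination, and $h$ maps it onto a subnilmanifold.
\item The foliation $\F$ is minimal if and only if there is no flat leaf with proper closure.
\end{enumerate}
\end{bigteo}

A toral automorphism is \emph{totally irreducible} if none of its positive powers preserves a proper nontrivial subtorus.

\begin{bigcor}[tori]\label{tB}
Let $f\in\A^r(\mathbb T^d)$, $r>1$, have a totally irreducible linear part. Then $\F$ is minimal.
\end{bigcor}

For $d=3$ the hypothesis always holds, and we recover the minimality announced in \cite{ACW}. The next result makes no assumption on $M$.

\begin{bigteo}[arbitrary manifolds]\label{tC}
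For every $r\in[2,\infty]$, there is a $C^1$-open and $C^r$-dense subset of $\A^r(M)$ on which $\F$ is minimal. The same holds among the elements of $\A^r(M)$ that preserve a given smooth volume.
\end{bigteo}

All three results rely on the theorem of \cite{ACW} recalled in Section~\ref{s.crit}.

\section{Preliminaries}

Fix $f\in\A^r(M)$, $r>1$. We use an adapted metric, in which the three bundles are almost orthogonal and, for some $\lambda<1$,
$$\|Df|_{E^s}\|<\lambda,\qquad \|Df^{-1}|_{E^u}\|<\lambda,\qquad \|Df|_{E^c_x}\|<\lambda\, m(Df|_{E^{uu}_x}).$$
Here $m(\cdot)$ is the conorm. The stable and unstable manifolds are denoted by $W^s$ and $W^u$. A subscript gives the radius of a closed disk in a leaf, and ``$\loc$'' stands for a fixed small radius. For nearby points $x,y$ we write
$$[y,x]=W^s_\loc(y)\cap W^u_\loc(x).$$
The letter $C$ denotes a constant that may change from line to line.

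\begin{re}\label{r.sides}
A leaf $L$ meets each small foliation box of the unstable manifold $W^u(L)$ in at most one plaque. Otherwise two distinct points of $L$ would be joined by an arc tangent to $E^c$, and a backward iterate of this arc would be a short transversal with both ends in one plaque. Now $W^u(L)$ is an increasing union of forward images of such boxes. Hence $W^u(L)\setminus L$ has exactly two components, each with boundary $L$. We call them the \emph{sides} of $L$.
\end{re}

A \emph{central curve} is a $C^1$ arc tangent to $E^c$. Every point is the midpoint of one, and each of them lies in an unstable manifold. In local arguments we fix an orientation of $E^c$.

\begin{lema}\label{l.central}
If $c$ is a short central curve near $x$, then $[c,x]$ is a central curve with the same orientation, and the lengths of $c$ and $[c,x]$ are comparable up to a uniform factor.
\end{lema}

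\begin{proof}
The union of the local stable manifolds through $c$ is a $C^1$ disk tangent to $E^s\oplus E^c$; see \cite[Proposition 3.4]{BBI} and \cite[Section 2]{GS}. Its intersection with $W^u_\loc(x)$ is $[c,x]$, which gives the first assertion.

Iterate both curves until the longer one reaches a fixed small length. By uniform continuity of the local stable holonomy, the other one then has length bounded below. Up to that time, the lengths grow exponentially and the stable distance between the curves decays exponentially. Since $\log\|Df|_{E^c}\|$ is H\"older, the two curves have been expanded by comparable factors.
\end{proof}

As in \cite{No}, consider the topological disk of codimension one
$$\Delta(x)=\bigcup_{z\in\F_\loc(x)}W^s_\loc(z).$$
Let $F(x,y)$ be the distance from $[y,x]$ to $\F_\loc(x)$, with the sign given by the orientation of $E^c$. For $y$ near $x$, the function $F(x,\cdot)$ vanishes exactly on $\Delta(x)$, and it is constant on local stable manifolds. By Lemma~\ref{l.central}, a short central curve meets $\Delta(x)$ at most once. It does meet $\Delta(x)$ if the distance from its midpoint to $x$ is much smaller than its length. Along the curve, $F(x,\cdot)$ is comparable to the signed length measured from the intersection point.

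\begin{re}\label{r.unif}
The local product map, the strong unstable plaques and the conjugacies given by structural stability are H\"older. Hence so is $F$. If $f$ is $C^2$, the metric, the H\"older exponents and all the constants above can be chosen uniformly on a $C^2$-neighborhood of $f$.
\end{re}

\section{A criterion for minimality}\label{s.crit}

\begin{de}
A leaf $L$ \emph{crosses itself} if there are $R>0$ and paths $\alpha:[0,1]\to W^u(L)$ and $\beta:[0,1]\to L$, continuous in the leaf topologies, such that
\begin{itemize}
\item $\beta(t)\in W^s_R(\alpha(t))$ for every $t$;
\item $\alpha(0)$ and $\alpha(1)$ lie on different sides of $L$.
\end{itemize}
We call $R$ the \emph{size} of the crossing. We denote by $\NC(f)$ the union of the leaves that do not cross themselves.
\end{de}

\begin{re}\label{r.open}
The maps $f^{\pm1}$ send crossings to crossings. A crossing involves only compact pieces of stable, unstable and strong unstable leaves, and these vary continuously with the point and with $f$ in the $C^1$ topology. So a crossing persists, with size at most $R+1$, for nearby leaves and nearby diffeomorphisms. Therefore $\NC(f)$ is either empty or an invariant lamination, and the condition $\NC(f)=\emptyset$ is $C^1$-open.
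\end{re}

Following \cite{ACW}, a lamination is \emph{$s$-transverse} if, for each of its leaves $L$ and each small $\delta>0$, there are paths $\gamma,\gamma':[0,1]\to L$ with two properties. First, $d(\gamma(t),\gamma'(t))<\delta$ for all $t$. Second, $\gamma'(0)$ and $\gamma'(1)$ lie on different sides of $\Delta(\gamma(0))$ and $\Delta(\gamma(1))$, the sides being transported along $\gamma$.

The next statement is Theorem C of \cite{ACW} together with its corollary. The property SH required there is automatic for us, since $E^c$ is uniformly expanded.

\begin{teo}[\cite{ACW}]\label{t.ACW}
Let $f\in\A^r(M)$, $r>1$. If $\Lambda$ is an invariant $s$-transverse lamination, then $\Lambda=M$ and $\F$ is minimal.
\end{teo}

\begin{pr}[criterion for minimality]\label{p.crit}
If an invariant lamination $\Lambda$ is disjoint from $\NC(f)$, then $\Lambda=M$ and $\F$ is minimal.
\end{pr}

\begin{proof}
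By Remark~\ref{r.open} and compactness, all the leaves of $\Lambda$ have crossings of size at most some $R$. Let $L\subset\Lambda$ be a leaf. Applying $f^n$ to a crossing of $f^{-n}(L)$, we get a crossing $(\alpha,\beta)$ of $L$ of size $\lambda^nR$.

The signed distance from $\alpha(t)$ to $L$, measured inside $W^u(L)$, changes sign. For small $\varepsilon$, restrict the paths to an interval on which this distance stays in $[-\varepsilon,\varepsilon]$ and goes from one end value to the other. By Remark~\ref{r.sides}, the restricted path $\alpha$ is $C\varepsilon$-close to a path $\gamma$ in $L$. If $n$ is large and $\varepsilon$ is small, then $\gamma$ and $\gamma'=\beta$ satisfy the definition above. So $\Lambda$ is $s$-transverse and Theorem~\ref{t.ACW} applies.
\end{proof}

\section{Leaves without crossings on nilmanifolds}

The goal of this section is the following result.

\begin{pr}\label{p.flat}
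If $M$ is a nilmanifold, every leaf in $\NC(f)$ is flat.
\end{pr}

It rests on a lemma in the spirit of the work of Moser and Bangert on hypersurfaces without self-intersections \cite{Mo,Ba}. In their setting such a hypersurface is only at bounded distance from a hyperplane. Here it is saturated by dense stable leaves, and this makes it an exact level set. We recall that the stable foliation of a hyperbolic automorphism of a nilmanifold is minimal.

\begin{lema}\label{l.nil}
Let $H^+,H^-\subset N$ be disjoint nonempty open sets, invariant under right multiplication by $N^s$, with
$$N\setminus(H^+\cup H^-)=\partial H^+=\partial H^-.$$
Suppose that, for every $g\in\Gamma$, one of the four sets $H^\pm\cap gH^\pm$ is empty. Then $H^\pm=\{\pm(\tau-c)>0\}$ for some nonzero continuous homomorphism $\tau:N\to\mathbb R$ and some $c\in\mathbb R$.
\end{lema}

\begin{proof}
Call $g\in N$ \emph{good} if one of the four sets is empty. This is a closed condition. The assumption on the boundaries gives
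\begin{equation}\label{e.equiv}
gH^+\cap H^-=\emptyset\iff gH^+\subset H^+\iff H^-\subset gH^-.
\end{equation}
We argue by induction on the nilpotency class. Let $Z$ be the last nontrivial term of the lower central series. It is a central vector group, in which $\Gamma\cap Z$ is a lattice. The group $Z\cap N^s$ preserves $H^\pm$, and $(\Gamma\cap Z)(Z\cap N^s)$ is dense in $Z$. So every element of $Z$ is good.

\begin{afir}
The set $P=\{z\in Z: zH^+\subset H^+\}$ is either $Z$ or a closed half-space $\{\ell\geq0\}$, where $\ell$ is a nonzero linear form.
\end{afir}

\begin{proof}[Proof of the claim]
We use additive notation in $Z$. By \eqref{e.equiv}, $P$ is a closed semigroup. For small $z$, the sets $H^+\cap zH^+$ and $H^-\cap zH^-$ are nonempty, so $z\in P$ or $-z\in P$. Taking multiples, we get $P\cup(-P)=Z$.

If $z\in P$ then $z/2\in P$, because $-z/2\in P$ would give $z/2=z-z/2\in P$. Hence $P$ is a closed convex cone. If $P\neq Z$, it lies in some half-space $\{\ell\geq0\}$, and it fills this half-space because $P\cup(-P)=Z$.
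\end{proof}

If $N=Z$, then $P\neq Z$ because $H^+\neq N$, and the lemma follows with $\tau=\ell$. If $N\neq Z$ and $P=Z$, the sets $H^\pm$ descend to $N/Z$ and we conclude by induction. It remains to exclude the case where $N\neq Z$ and $P=\{\ell\geq0\}$.

In that case choose $z\in\Gamma\cap Z$ with $\ell(z)>0$, so that $zH^+\subsetneq H^+$. Since $Z\subset[N,N]$, after replacing $z$ by a power we may assume that $z\in[\Gamma,\Gamma]$. Put
$$B=\{p\in N:\ z^np\in H^+\text{ and }z^{-n}p\in H^-\text{ for all large }n\}.$$
By \eqref{e.equiv}, it is enough that the condition holds for one $n\geq1$. So $B$ is open and right $N^s$-invariant. It is nonempty because $z^{-1}\notin P$.

\begin{afir}
We have $B=N$, and for every $g\in\Gamma$ there is $m$ such that
\begin{equation}\label{e.sand}
z^mH^+\subset gH^+\subset z^{-m}H^+.
\end{equation}
\end{afir}

\begin{proof}[Proof of the claim]
Suppose that $g\in\Gamma$ and $p\in B\cap gB$. Take $n$ with $z^np\in H^+\cap gH^+$ and $z^{-n}p\in H^-\cap gH^-$, and let $m=2n$. Then
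$$z^{3n}p\in z^mH^+\cap gH^+,\qquad z^{-n}p\in z^mH^-\cap gH^-,\qquad z^np\in z^mH^-\cap gH^+.$$
Since $z^{-m}g$ is good, the fourth set $z^mH^+\cap gH^-$ is empty. This is the first inclusion in \eqref{e.sand}. The second follows by exchanging $H^\pm$ and $gH^\pm$. Together with \eqref{e.equiv}, they give $gB=B$.

So the $\Gamma$-translates of $B$ are pairwise equal or disjoint. They are open, and they cover $N$ because the stable foliation is minimal. As $N$ is connected, $B=N$. Hence the previous paragraph applies to every $g\in\Gamma$.
\end{proof}

Since $B=N$, the sets $H^+\cap gH^+$ and $H^-\cap gH^-$ are nonempty for every $g\in\Gamma$. So any two $\Gamma$-translates of $H^+$ are nested. By \eqref{e.sand}, there is a largest integer $q(g)$ with $gH^+\subset z^{q(g)}H^+$, and then $z^{q(g)+1}H^+\subset gH^+$. As $z$ is central,
$$|q(gg')-q(g)-q(g')|\leq2\qquad\text{and}\qquad q(z^n)=n.$$
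Thus $g\mapsto\lim q(g^n)/n$ is a homogeneous quasimorphism with value $1$ at $z$. On an amenable group, every homogeneous quasimorphism is a homomorphism. This contradicts $z\in[\Gamma,\Gamma]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.flat}]
Let $L\subset\NC(f)$ be a leaf, and let $\widetilde L\subset xN^u$ be a lift of $h(L)$. The product map $xN^u\times N^s\to N$ is a homeomorphism. Let $H^\pm$ be the $N^s$-saturations of the two components of $xN^u\setminus\widetilde L$. They are connected, and their common boundary is $\widetilde LN^s$.

Suppose that the four sets $H^\pm\cap gH^\pm$ are nonempty for some $g\in\Gamma$. Then $H^+$ and $H^-$ both meet $g\widetilde LN^s$, and so they both meet $g\widetilde L$. Take a path in $g\widetilde L$ from $H^-$ to $H^+$, and project it to $xN^u$ along the cosets of $N^s$. The path and its projection descend, through $h^{-1}$, to a crossing of $L$. This is impossible.

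So Lemma~\ref{l.nil} applies. The homomorphism $\tau$ vanishes on $N^s$, because $H^+$ is right $N^s$-invariant. Finally $\widetilde L=xN^u\cap\{\tau=c\}$ is a coset of $N^u\cap\ker\tau$.
\end{proof}

\section{Central curves: one-sided contacts}\label{s.contact}

We now return to an arbitrary manifold. We show that a leaf without crossings produces two plaques that touch, along stable manifolds, on a large set. For a related result on laminations without periodic points, see \cite[Section 4]{CP}.

\begin{pr}\label{p.fat}
If $\NC(f)\neq\emptyset$, there are a strong unstable disk $D$ and a nearby point $p$ such that
\begin{enumerate}
\item $[y,p]\neq y$ for every $y\in D$;
\item $F(p,\cdot)\geq0$ on $D$, or $F(p,\cdot)\leq0$ on $D$;
\item $F(p,\cdot)$ vanishes on a subset of $D$ of positive Lebesgue measure.
\end{enumerate}
\end{pr}

For nearby points $y,p$, let $d^s(y,p)$ be the stable distance from $y$ to $[y,p]$, and let $d^u(y,p)$ be the unstable distance from $[y,p]$ to $p$. Fix $b>0$ much smaller than the local radius, and put $a=b/\max\|Df^{-1}\|$. For $0<\eta<a$, we say that $y\in\NC(f)$ is \emph{$\eta$-doubled} if there is a point $p$ \emph{in the leaf of $y$} with
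$$a\leq d^s(y,p)\leq b\qquad\text{and}\qquad d^u(y,p)\leq\eta.$$
We call $p$ a \emph{partner} of $y$.

\begin{lema}\label{l.doubled}
There is $\varepsilon>0$ with the following property. For every $\eta$, some disk $\F_a(x)\subset\NC(f)$ contains a set of $\eta$-doubled points of relative measure greater than $\varepsilon$.
\end{lema}

\begin{proof}
Suppose that $\varepsilon$ fails for some $\eta$. Fix a disk $D=\F_a(x)\subset\NC(f)$, with normalized Lebesgue measure. Cover $f^j(D)$ by disks of radius $a$ with bounded multiplicity. By bounded distortion along $\F$, the set of $y\in D$ such that $f^j(y)$ is $\eta$-doubled has measure at most $C_0\varepsilon$. The constant $C_0$ does not depend on $j\geq 0$, $\varepsilon$ or $\eta$.

Let $J(y)\subset\{0,\dots,n\}$ be the set of times at which the orbit of $y$ is $\eta$-doubled. By Markov's inequality, the set
$$G_n=\{y\in D:\ \#J(y)\leq2C_0\varepsilon(n+1)\}$$
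has measure at least $1/2$. Take a finite partition $\mathcal P$ of $M$, independent of $\eta$, such that $d^s<a$ for any two points of a cell. Take also a finite partition $\mathcal P_\eta$ such that $d^s<a$ and $d^u\leq\eta$ for any two points of a cell. Divide $G_n$ into classes according to three data:
\begin{itemize}
\item the set $J(y)$;
\item the cells of $\mathcal P$ containing $f^j(y)$, for $j\in J(y)$;
\item the cell of $\mathcal P_\eta$ containing $f^n(y)$.
\end{itemize}
There are at most $C_\eta e^{\kappa n}$ classes, where $\kappa$ is independent of $\eta$ and tends to $0$ with $\varepsilon$.

Let $y,y'$ be in the same class. We claim that the pair $(f^j(y),f^j(y'))$ satisfies $d^s<a$ and $d^u\leq\eta$ for all $0\leq j\leq n$. This is true for $j=n$. If it is true for $j+1$, then at time $j$ we have $d^s<b$ and $d^u\leq\eta$. If $d^s\geq a$, then $f^j(y')$ is a partner of $f^j(y)$, so $j\in J(y)$. The two points then lie in one cell of $\mathcal P$, a contradiction. This proves the claim.

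The points $y,y'$ start in one plaque and stay $2a$-close up to time $n$. So their iterates stay in a common plaque, and their distance in $D$ is at most $C\lambda^n$. Each class therefore has measure at most $C\lambda^n$, and $1/2\leq CC_\eta e^{\kappa n}\lambda^n$ for all $n$. This is false once $\varepsilon$ is so small that $e^\kappa\lambda<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.fat}]
Fix $\eta$, let $D_\eta=\F_a(x)$ be given by Lemma~\ref{l.doubled}, and let $L$ be its leaf. For each $y\in D_\eta$ choose a positively oriented central curve $c_y$, parametrized by arclength, with $c_y(0)=y$. We take its length much larger than $b$ and much smaller than the local radius. If $p\in L$ and $d(p,x)\leq3b$, then $c_y$ meets $\Delta(p)$ at a single point $c_y(\varphi_p(y))$. The number $-\varphi_p(y)$ has the same sign as $F(p,y)$ and comparable size. Also $\varphi_x=0$.

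\begin{afir}
Any two of the functions $\varphi_p,\varphi_q$ satisfy $\varphi_p\leq\varphi_q$ or $\varphi_p\geq\varphi_q$ on all of $D_\eta$.
\end{afir}

\begin{proof}[Proof of the claim]
Otherwise $F(q,\cdot)$ takes both signs on $\Delta(p)$, and hence on $\F_\loc(p)$. Join two points of opposite signs by a path $\beta$ in this plaque. Then $\alpha=[\beta,q]$ and $\beta$ form a crossing of $L$.
\end{proof}

Choose a finite $\eta$-dense subset of the $\eta$-doubled points of $D_\eta$, and a partner for each of its points. If $p$ is a partner of $y$, then $|\varphi_p(y)|\leq C\eta$. By the claim with $q=x$, each $\varphi_p$ is nonnegative or nonpositive. Let $p^+_\eta$ give the smallest of the nonnegative functions, and let $p^-_\eta$ give the largest of the nonpositive ones. If one of these families is empty, use the other point twice. Then every point $y$ of the finite set satisfies
$$\min\{|F(p^+_\eta,y)|,\ |F(p^-_\eta,y)|\}\leq C\eta.$$

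Let $\eta\to0$ along a sequence such that $D_\eta\to D$ and $p^\pm_\eta\to p^\pm$, and such that the closures of the sets of doubled points converge to a compact set $E\subset D$. The relative measure of $E$ is at least $\varepsilon$. At each point of $E$, one of the functions $F(p^\pm,\cdot)$ vanishes. So (3) holds for one of the points $p^\pm$. Item (2) passes to the limit. Item (1) holds because $d^s(y,p^\pm)\geq a$ for some $y\in D$.
\end{proof}

Only finitely many of these contacts will be needed, but we must control their recurrence.

\begin{de}
A \emph{$k$-contact of radius $s$} is a tuple $(f,x,x',y_1,\dots,y_k)$ such that
\begin{itemize}
\item $x'\in W^s_\loc(x)\setminus\{x\}$, and $F(x',\cdot)$ does not take both signs on $\F_s(x)$;
\item the points $y_i\in\F_{s/2}(x)$ are distinct and $F(x',y_i)=0$.
\end{itemize}
We write $y_i'=[y_i,x']$. Fix $s'\geq s$, tending to $0$ with $s$, such that $[\F_s(x),x']\subset W^u_{s'/2}(x')$ always holds. Let $B_n$ and $B_n'$ be the balls of radius $4\lambda^ns'$ around $f^{-n}(x)$ and $f^{-n}(x')$. The contact is \emph{admissible} if
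\begin{enumerate}
\item[(a)] the stable manifolds $f^n(W^s(z))$, for $n\in\mathbb Z$ and $z\in\{x,y_1,\dots,y_k\}$, are pairwise distinct;
\item[(b)] there is $c>0$ such that $d(y_i,B_n\cup B'_n)\geq cn^{-2}$ for all $i$ and all $n\geq1$.
\end{enumerate}
\end{de}

\begin{lema}\label{l.adm}
If $\NC(f)\neq\emptyset$, then for every $k$ there is an admissible $k$-contact of arbitrarily small rational radius.
\end{lema}

\begin{proof}
Let $D$ and $p$ be given by Proposition~\ref{p.fat}, and let $x_0$ be the center of $D$. The points of $D$ within distance $n^{-2}$ of $f^{-n}(x_0)$ or $f^{-n}(p)$ have measure $O(n^{-2})$. By the Borel--Cantelli lemma, there are $n_0$ and an uncountable set $E$ of zeros of $F(p,\cdot)$, interior to $D$, that avoids all these sets for $n\geq n_0$. A stable manifold meets $D$ in a countable set, so we may assume that $E$ misses the periodic stable manifolds.

Let $x\in E$ be a condensation point of $E$, and put $x'=[x,p]\in\F_\loc(p)$. The backward orbits of $x$ and $x'$ are exponentially asymptotic to those of $x_0$ and $p$. After increasing $n_0$, we get $d(E,B_n\cup B_n')\geq n^{-2}/2$ for all $n\geq n_0$ and all small $s$.

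Since $W^s(x)$ is not periodic, $x$ differs from $f^{-n}(x)$ and $f^{-n}(x')$ for $n\geq1$. So, if $s$ is small, $\F_s(x)$ is at positive distance from $B_n\cup B_n'$ for $1\leq n<n_0$. Finally, $E\cap\F_{s/2}(x)$ is uncountable, so we can choose $y_1,\dots,y_k$ in it, one after another, satisfying (a).
\end{proof}

\section{Generic absence of multiple contacts}

We now remove the contacts by a perturbation. The argument is a dimension count: a $k$-contact imposes $k$ independent conditions, while the pair $(x,x')$ ranges over a space of fixed dimension. Counts of this kind are used in \cite{Ts}. For a $C^1$ perturbation with a similar purpose, see \cite{CPS}.

Fix an open set $\mathcal U\subset\A^2(M)$ on which the constants of Remark~\ref{r.unif} are uniform. We write $F_g$ for the function $F$ associated with $g$. Let $\nu>0$ be a H\"older exponent for all the functions $F_{g'}(\phi(\cdot),\phi(\cdot))$, where $g'\in\mathcal U$ and $\phi$ conjugates a nearby $g\in\mathcal U$ to $g'$. Fix an integer
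$$k>2\dim M/\nu.$$

\begin{pr}\label{p.pert}
Every admissible $k$-contact of small radius $s$, with $f\in\mathcal U$, has a closed neighborhood $\mathcal W\subset\mathcal U\times M^{k+2}$ with the following property. There is a smooth family of diffeomorphisms $(\Phi_t)_{t\in\mathbb R^k}$, with $\Phi_0=\mathrm{id}$, such that for every $g$ in the projection of $\mathcal W$ and almost every small $t$, the map $g\circ\Phi_t$ has no $k$-contact of radius $s$ in $\mathcal W$. The maps $\Phi_t$ can be taken volume-preserving.
\end{pr}

\begin{proof}
Let $e_i$ be the positive unit vector of $E^c(y_i)$. For small $\rho>0$, take smooth divergence-free vector fields $X_i$, supported in the disjoint balls $B(y_i,\rho)$, with $|X_i|\leq C$ and $|DX_i|\leq C/\rho$. We require that $X_i$ is constant and equal to $e_i$ on $B(y_i,\rho/2)$, in a volume-preserving chart. Let $\Phi_t$ be the time-one map of $-\sum t_iX_i$, and let $S$ be the union of the supports. We use the maximum norm for $t$.

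Admissibility gives two facts.
\begin{enumerate}
\item[(i)] There is $m=m(\rho)$, tending to $\infty$ as $\rho\to0$, such that the following holds. For $|n|\leq m$, the images under $f^n$ of the closed $\rho$-balls around $x,x',y_i,y_i'$ miss $S$, except for the balls around the points $y_i$ when $n=0$.
\item[(ii)] If $\rho$ is small, the closures of $B_n$ and $B_n'$ miss $S$ for $1\leq n\leq\rho^{-1/3}$.
\end{enumerate}
Given $\rho$, we take $\mathcal W$ and the range of $t$ small enough for three things to hold. The maps $g_t=g\circ\Phi_t$ lie in $\mathcal U$. The points of any contact in $\mathcal W$, and their continuations as $t$ varies, are $\rho/4$-close to the original ones. The disjointness in (i) and (ii) holds for these points and maps.

Let $h_t$ be the conjugacy near the identity with $h_t\circ g=g_t\circ h_t$. Write
$$z_t=h_t(z),\qquad F_t(x,y)=F_{g_t}(x_t,y_t).$$
From now on we label points by means of $h_t$. So a contact $(x,x',y_1,\dots,y_k)$ \emph{at the parameter $t$} means that the images of these points under $h_t$ form a contact for $g_t$ in $\mathcal W$. The conjugacies preserve the local product map.

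\begin{afir}\label{c.est}
There are constants $\kappa_i>0$, independent of $\rho$, and a function $\epsilon=\epsilon(\rho)$ tending to $0$ with $\rho$, such that every contact at a parameter $t$ satisfies, for every small $t'$,
$$|F_{t'}(x,y_i)-\kappa_i(t_i'-t_i)|\leq\epsilon|t'-t|,\qquad |F_{t'}(x',y_i)|\leq\epsilon|t'-t|.$$
\end{afir}

\begin{proof}[Proof of the claim]
We first follow the points. The map $t\mapsto z_t$ is $C^1$; see \cite{LMM}. Differentiating the conjugacy equation and taking the bounded solution, we get
\begin{equation}\label{e.der}
\frac{\partial z_t}{\partial t_i}=\sum_{n\geq0}Dg_t^{-n}X_i^u(g_t^nz_t)-\sum_{n\geq1}Dg_t^{n}X_i^s(g_t^{-n}z_t),
\end{equation}
where $X_i^s$ and $X_i^u$ are the stable and unstable components for $g_t$. By (i), when the parameter goes from $t$ to $t'$, the points $x$, $x'$ and $y_i'$ move by at most $C\lambda^m|t'-t|$. For $y_i$ there is also the term $n=0$. Since $e_i\in E^u$, this point moves by $(t_i'-t_i)e_i$, up to an error $o(1)|t'-t|$ as $\rho\to0$.

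We next follow the plaques. Put $u_n=g_t^{-n}(x_t)$ and $\bar u_n=g_{t'}^{-n}(x_{t'})$. By \eqref{e.der} and (i),
\begin{equation}\label{e.un}
d(u_n,\bar u_n)\leq C\min\{1,\lambda^{m-n}\}\,|t'-t|.
\end{equation}
Use the exponential chart at $u_n$ for $g_t$, and the same chart translated to $\bar u_n$ for $g_{t'}$. The two maps become local maps $G_n$ and $\bar G_n$ from chart $n$ to chart $n-1$, both fixing the origin. The strong unstable plaques of $u_n$ and $\bar u_n$ become graphs of maps $\psi_n,\bar\psi_n:E^{uu}\to E^s\oplus E^c$ over the ball of radius $\lambda^ns'$. These maps vanish at $0$ and have small slope.

By domination, the graph transform contracts the norm $\|\psi\|_*=\sup|\psi(v)|/|v|$ by the factor $\lambda$; see \cite{HPS}. Hence
$$\|\psi_0-\bar\psi_0\|_*\leq C\sum_{n\geq1}\lambda^n\operatorname{Lip}(G_n-\bar G_n).$$
For $n\leq\rho^{-1/3}$, both maps coincide with $g$ on the relevant domain, by (ii). As $g$ is $C^2$, we get $\operatorname{Lip}(G_n-\bar G_n)\leq Cd(u_n,\bar u_n)$. For larger $n$ we have $\operatorname{Lip}(G_n-\bar G_n)\leq C|t'-t|/\rho$. With \eqref{e.un}, this gives
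$$\|\psi_0-\bar\psi_0\|_*\leq C\bigl(m\lambda^m+\rho^{-1}\lambda^{\rho^{-1/3}}\bigr)|t'-t|=o(1)|t'-t|.$$
So the plaque of $x$ moves by $o(1)|t'-t|$. The same proof applies to the plaque of $x'$.

At the parameter $t$, the points $y_i$ and $y_i'$ lie on the plaques of $x$ and $x'$ respectively. The claim follows, with $\kappa_i$ equal to the distance from $e_i$ to $E^{uu}$ at the original point $y_i$.
\end{proof}

Consider the contacts for which $F_t(x',\cdot)$ is nonnegative on the plaque of $x$. The other sign is treated in the same way. For such a contact, and for $y$ close to one of the points $y_i$,
\begin{equation}\label{e.oneside}
F_t(x,y)\leq C\max\{F_t(x',y),0\}.
\end{equation}
Indeed, suppose that $F_t(x,y)>0$. Then $[y_t,x_t]$ is the end of a positive central curve, of length at least $F_t(x,y)$, that starts on $\F_s(x_t)$. By Lemma~\ref{l.central}, its projection to $W^u_\loc(x'_t)$ is a positive central curve of comparable length. The projection starts on or above the plaque of $x'_t$, which proves \eqref{e.oneside}.

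Now take a contact $(x,x',y_1,\dots,y_k)$ at a parameter $t$, and a contact with base points $w,w'$ at a parameter $t'$. Let $\delta=d(x,w)+d(x',w')$. By Claim~\ref{c.est} and H\"older continuity,
\begin{align*}
F_{t'}(w,y_i)&\geq\kappa_i(t_i'-t_i)-\epsilon|t'-t|-C\delta^\nu,\\
F_{t'}(w',y_i)&\leq\epsilon|t'-t|+C\delta^\nu.
\end{align*}
Applying \eqref{e.oneside} to the second contact, we obtain
$$t_i'-t_i\leq C\epsilon|t'-t|+C\delta^\nu\qquad(1\leq i\leq k),$$
with $C$ independent of $\rho$. Exchanging the two contacts gives the same bound for $t_i-t_i'$. We fix $\rho$ so that $C\epsilon<1/2$, and conclude that
$$|t'-t|\leq2C\delta^\nu.$$
Thus the parameters carrying such a contact form the image of a subset of $M\times M$ under a $\nu$-H\"older map. This image has Hausdorff dimension at most $2\dim M/\nu<k$, so it has zero Lebesgue measure in $\mathbb R^k$.
\end{proof}

\section{Proof of the main results}

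\begin{proof}[Proof of Theorem~\ref{tA}]
Let $\Lambda\neq M$ be an invariant lamination. By Proposition~\ref{p.crit}, the invariant lamination $\Lambda\cap\NC(f)$ is nonempty. It equals $\Lambda$ when $\Lambda$ is dynamically minimal. Its leaves are flat by Proposition~\ref{p.flat}. This proves (1).

Let $L$ be a flat leaf, so that $h(L)$ is an orbit of $V$. The closure of this orbit is a subnilmanifold \cite{Ra}. The group $V$ acts minimally on it, because translations of a nilmanifold are distal \cite{AGH}. By continuity of $\F$, each leaf in $\overline L$ is mapped into an orbit of $V$. It is mapped onto that orbit, since both are closed connected hypersurfaces of an unstable manifold. This proves (2).

For (3), suppose that $\F$ is not minimal. Then $\NC(f)\neq\emptyset$, by Proposition~\ref{p.crit} with $\Lambda=M$. So there is a flat leaf, and by (2) it is not dense. The converse is clear.
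\end{proof}

\begin{proof}[Proof of Corollary~\ref{tB}]
By Proposition~\ref{p.crit}, we may assume that $\NC(f)\neq\emptyset$. The compact $A$-invariant set $h(\NC(f))$ contains the closure of an affine subspace of positive dimension. So it contains a coset of a nontrivial subtorus $T$. Choose such a $T$ of maximal dimension.

Suppose that the subtori $A^nT$ are all distinct. A subsequence converges to a subtorus $T_\infty$, and a coset of $T_\infty$ lies in $h(\NC(f))$. The quotient $\mathbb T^d/T_\infty$ has no small subgroups, so $T_\infty$ contains almost all terms of the subsequence. Hence $\dim T_\infty>\dim T$, contrary to the choice of $T$. So $T$ is periodic, and total irreducibility gives $T=\mathbb T^d$.

Therefore all leaves are flat. Those in one unstable manifold are mapped to disjoint hyperplanes, which must be parallel. This unstable manifold is dense, so all leaves have the same direction $V$. Then $AV=V$, and the closure of $V$ in $\mathbb T^d$ is a nontrivial invariant subtorus. It is the whole torus, so every leaf is dense.
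\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
Let $\mathcal O$ be the set of $f\in\A^r(M)$ with $\NC(f)=\emptyset$. It is $C^1$-open by Remark~\ref{r.open}, and $\F$ is minimal on it by Proposition~\ref{p.crit}. It suffices to prove that $\mathcal O$ is $C^r$-dense in $\mathcal U\cap\A^r(M)$, for $\mathcal U$ and $k$ as in the previous section.

For each small rational $s$, the admissible $k$-contacts of radius $s$ form a subset of the second countable space $\mathcal U\times M^{k+2}$. So they are covered by countably many of the neighborhoods $\mathcal W$ of Proposition~\ref{p.pert}. For each of these, let $\mathcal B_{\mathcal W}$ be the set of $g\in\A^r(M)$ having a $k$-contact of radius $s$ in $\mathcal W$. This set is closed, since $M$ is compact and being a contact is a closed condition in $\mathcal W$. It has empty interior in the $C^r$ topology, by Proposition~\ref{p.pert}.

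By Lemma~\ref{l.adm}, every element of $\mathcal U\cap\A^r(M)$ outside $\mathcal O$ lies in one of these countably many sets. Baire's theorem gives the density of $\mathcal O$. The maps $\Phi_t$ preserve the volume, so the same proof works in the conservative case.
\end{proof}

\section{Final considerations}

Some hypothesis on the linear part is needed in Corollary~\ref{tB}. Let $A_1,A_2$ be hyperbolic automorphisms of $\mathbb T^2$, with $A_1$ the more expanding one. For $A_1\times A_2$, the closures of the strong unstable leaves are the tori $\mathbb T^2\times\{y\}$. If a $C^1$-small perturbation leaves $\mathbb T^2\times\{0\}$ invariant, this torus is still a lamination. Theorem~\ref{tA} says that on a nilmanifold every failure of minimality comes from a subnilmanifold in this way. Theorem~\ref{tC} says that such examples are nowhere dense.

When $\F$ is not minimal, Theorem~\ref{tA} describes the dynamically minimal laminations. It does not describe the closure of every leaf, so a part of \cite[Problem 1]{ACW} remains open.

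\begin{q}
On a nilmanifold, is every leaf either dense or flat?
\end{q}

The goal in \cite{ACW} is formulated for every $r>1$. We used two derivatives in Claim~\ref{c.est}, to make the plaques depend on the parameter in a Lipschitz way. For $1<r<2$, smoothing and Theorem~\ref{tC} give density only in the $C^{r'}$ topologies with $r'<r$.

\begin{q}
Does Theorem~\ref{tC} hold in the $C^r$ topology for $1<r<2$?
\end{q}

Finally, all our arguments use that the disks $\Delta$ have codimension one. They say nothing about a center bundle of higher dimension.

\end{document}
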